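# The sharp threshold for anisotropic bootstrap percolation in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $(a_1,\dots,a_d)$ model of bootstrap percolation, a site sees the $a_i$ nearest sites in each of the directions $\pm e_i$, and becomes infected when half of the sites it sees are infected. For $d=3$, van Enter and Fey determined the double logarithm of the critical length up to a constant factor and conjectured a sharp threshold. We prove a sharp threshold, with an explicit constant, for every $d\ge2$ and every $(a_1,\dots,a_d)$. This also proves their two-dimensional conjecture and disproves their monotonicity conjecture in three dimensions.

## 1. Introduction

Fix $d\ge 2$ and integers $1\le a_1\le\dots\le a_d$, and put $r=a_1+\dots+a_d$. The *neighbours* of $v\in\mathbb Z^d$ are the sites $v\pm je_i$ with $1\le j\le a_i$. A site with at least $r$ infected neighbours becomes infected, and infected sites stay infected. Write $\langle K\rangle$ for the set eventually infected from $K$. Let $A$ contain each site independently with probability $p$, and set
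$$P(L,p)=\mathbb P\big(\langle A\cap[L]^d\rangle=[L]^d\big),\qquad L_c(p)=\min\{L:P(L,p)\ge 1/2\}.$$
We write $a=a_1$, $b=a_2$ and $\ell=\log(1/p)$, and use $\log_{(k)}$ and $\exp_{(k)}$ for iterates.

### Previous results

For $d=3$, van Enter and Fey [EF, Theorem 3.1] showed that $\log\log L_c$ has order $p^{-a}$ if $a=b$, and order $p^{-a}\ell^2$ if $a<b$. Blanquicett [Bl] proved the same for $\log_{(d-1)}L_c$ in all dimensions, and also for some smaller infection thresholds, which we do not consider. Both results leave a constant factor undetermined.

Sharp thresholds were known for the following models.

* The nearest-neighbour models $(1,\dots,1)$. These are due to Holroyd [H] for $d=2$, to Balogh, Bollobás and Morris [BBM] for $d=3$, and to Balogh, Bollobás, Duminil-Copin and Morris [BBDM] in general.
* The planar models $(1,b)$, due to Duminil-Copin and van Enter [DE]. Lower-order terms are in [DEH].
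* The planar models $(a,a)$. These fall under a general theorem of Duminil-Copin and Hartarsky [DH] on infection times, in which the constant is defined implicitly.

To our knowledge, no sharp threshold was known for any of these models with $d\ge3$ other than $(1,\dots,1)$, or with $d=2$ and $1<a<b$.

### The new result

Consider the process on $\mathbb Z$ in which a site becomes infected when $a$ sites within distance $a$ of it are infected. Let $\mathcal Z_a$ be the family of $a$-element sets $Z$ with $\min Z=0$ that infect all of $\mathbb Z$. Each such set lies in $[0,2a]$. Define
$$u_a=|\mathcal Z_a|,\qquad v_a=\#\{(Z,z):Z\in\mathcal Z_a,\ z\in Z,\ Z\subset[z-a,z+a]\},\qquad \kappa=u_a+(r-a)v_a .$$
For $a=1,2,3$ this gives $\kappa=r$, $4(r-1)$ and $14(r-2)$ respectively.

When $a=b$ we also need a function $g$ on $(0,\infty)$. If $a\ge2$, let $g(x)=-\log(1-e^{-\kappa x})$. If $a=1$, let $g(x)=-\log\beta$, where $\beta\in(0,1)$ is the positive root of
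$$\beta^2=(1-q^{r-1})\beta+(1-q)q^{r-1},\qquad q=e^{-x}.\tag{1}$$
Finally, put
$$F=F(p)=\begin{cases}\dfrac{(b-a)^2}{4\kappa}\,p^{-a}\ell^2&\text{if }a<b,\\[2ex] p^{-a}\displaystyle\int_0^\infty g(x)\,dx&\text{if }a=b.\end{cases}\tag{2}$$
For $a=b\ge2$ the integral equals $\pi^2/(6\kappa)$. For $a=b=1$ it is the constant $\lambda(r,r)$ of [BBM, BBDM].

**Theorem.** *Let $d\ge2$, $1\le a_1\le\dots\le a_d$ and $\varepsilon>0$. As $p\to0$,*
$$P(L,p)\to\begin{cases}0&\text{if }L\le\exp_{(d-1)}((1-\varepsilon)F),\\ 1&\text{if }L\ge\exp_{(d-1)}((1+\varepsilon)F).\end{cases}$$
*In particular, $\log_{(d-1)}L_c=(1+o(1))F$.*

Here are some three-dimensional examples.

| Model | Asymptotic value of $\log\log L_c$ |
|---|---|
| $(1,1,2)$ | $\lambda(4,4)\,p^{-1}$, where $\lambda(4,4)\approx0.3198$ |
| $(1,b,c)$ with $b\ge2$ | $\frac{(b-1)^2}{4(1+b+c)}\,p^{-1}\ell^2$ |
| $(2,2,2)$ | $\frac{\pi^2}{120}\,p^{-2}$ |
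| $(2,3,4)$ | $\frac1{128}\,p^{-2}\ell^2$ |

The theorem settles both conjectures of [EF].

* **Conjecture 3.3** asserts that the planar model with $a<b$ has a sharp constant $C_{a,b}$, strictly increasing in $b$. This is true, with $C_{a,b}=(b-a)^2/(4(u_a+bv_a))$.
* **Conjecture 3.4** first asserts a sharp threshold for every $(a,b,c)$, which is true. It then asserts that the threshold length cannot decrease when $b$ increases and $a,c$ do not decrease. This is false: the constant is $1/20$ for $(1,2,2)$ and $1/21$ for $(1,3,17)$.

### Method and credit

The only external results we use are the Harris and van den Berg–Kesten (BK) inequalities. We do borrow several ideas:

* merging processes [AL, BDMS];
* slicing into slabs with infected surroundings [CC];
* blocking a slab from both sides, and equation (1) [BBM, BBDM];
* hierarchies and their variational functional [H];
* helping sets [DH];
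* the growth trajectory for $a<b$ [EH, DE];
* growth face by face [S].

Two features of the proof make the general case manageable. First, we prove the two-dimensional estimate in a region whose thickness is polynomial in $1/p$. A typical slab of that thickness is not crossed at all, so the induction on dimension is short. Second, when $a<b$, a connected infected set can be wide without paying the full cost of sideways growth. We show instead that a *tall* connected set forces a long run of columns that do pay this cost. This argument needs no hierarchies.

**Conventions.** Let $\mathbb N=\{1,2,\dots\}$, $D=2\max_i a_i$ and $n=\lceil p^{-2r}\rceil$. Distances and diameters are in the supremum norm. A set is *connected* if it is connected when sites at distance at most $D$ are joined. We always take $p$ sufficiently small. Implicit constants may depend on the model and on fixed parameters, but not on $p$.

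## 2. Deterministic tools

A *domain* is a product $\Lambda=\prod_i\Lambda_i$ of intervals of $\mathbb Z$, each with at least $D$ elements and at least one equal to $\mathbb Z$. Direction $i$ is *free* if $\Lambda_i=\mathbb Z$. We regard the outside of a domain as infected, and put
$$\langle K\rangle_\Lambda=\Lambda\cap\langle K\cup\Lambda^c\rangle .$$
A site $v\in\Lambda$ has at most $a_i$ neighbours outside $\Lambda$ in direction $i$, with equality exactly when $v_i$ is an endpoint of $\Lambda_i$. So it needs at least $\sum_{i\text{ free}}a_i$ infected neighbours inside $\Lambda$. In particular, $\langle\emptyset\rangle_\Lambda=\emptyset$.

For domains $\Lambda'\subset\Lambda$, induction on time gives two properties.

**(P1)** Each component $S$ of $\langle K\rangle_\Lambda\cap\Lambda'$ is contained in $\langle K\cap S\rangle_{\Lambda'}$.

**(P2)** If $K\subset\Lambda'$ and $\langle K\rangle_{\Lambda'}$ is at distance more than $D$ from $\Lambda\setminus\Lambda'$, then $\langle K\rangle_{\Lambda'}\subset\langle K\rangle_\Lambda$.

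Let $J\subset\Lambda_i$ be a finite interval with $|J|\ge D$, and suppose that the *slab* $\Lambda'=\{v\in\Lambda:v_i\in J\}$ is a domain. A connected subset of $\Lambda$ *crosses* $J$ if it has a site with $v_i<\min J+D$ and a site with $v_i>\max J-D$. By taking a subpath, it then has a connected subset inside $\Lambda'$ that crosses $J$. A set $X$ *traverses* $\Lambda'$ if some connected subset of $\langle X\rangle_{\Lambda'}$ crosses $J$. From (P1) we get:

**(P3)** If a connected subset of $\langle X\rangle_\Lambda$ crosses $J$, then $X\cap\Lambda'$ traverses $\Lambda'$.

If $i$ is the only free direction of $\Lambda$, an *edge* of $\Lambda$ is a line in direction $i$ whose other coordinates are all endpoints. A finite set $K$ *spreads* in $\Lambda$ if $\langle K\rangle_\Lambda$ contains an edge. This requires $|K\cap\Lambda|\ge a_i$. By convention, nothing spreads in a domain with two or more free directions.

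**Lemma 1.** *Let $K\subset\Lambda$ be finite and nonempty, with bounding box $\prod_j J_j$.*

*(a) Suppose a direction other than $j$ is free. Then the $j$-th coordinates of $\langle K\rangle_\Lambda$ are within distance $D$ of $J_j$. If $j$ is also free, they lie in $J_j$.*

*(b) If $i$ is the only free direction and $K$ does not spread, then the $i$-th coordinates of $\langle K\rangle_\Lambda$ lie in $J_i$.*

*Proof.* (a) Replace $\Lambda_j$ by a component of $\Lambda_j\setminus J_j$ with at least $D$ elements. The result is a domain that misses $K$, so by (P1) it stays healthy.

(b) Consider a first infected site $v$ with $v_i\notin J_i$. It has at most $a_j$ infected neighbours in each direction $j$, so equality holds for all $j$. Thus $v$ lies on an edge, and $a_i$ consecutive sites of that edge are already infected. These infect the whole edge. ∎

### Clusters

Partition a finite set $X$ into singletons. Repeatedly merge, in a fixed order, two parts whose bounding boxes are within distance $3D$. The final parts are the *clusters* of $X$. By induction, every part $K$ that arises has diameter at most $3D(|K|-1)$.

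For $M\ge2$, call $X$ *$M$-sparse* if no $M$ of its sites form a set of diameter at most $6DM$. Put $G(M)=7DM$.

**Lemma 2.** *(a) An $M$-sparse cluster has diameter less than $3DM$.*

*(b) Suppose no cluster of $X$ spreads in $\Lambda$. Then every connected set $S\subset\langle X\rangle_\Lambda$ lies in $\langle K\rangle_\Lambda$ for a single cluster $K$. If $S$ crosses an interval of length at least $G(M)$, then $K$ is not $M$-sparse.*

*Proof.* (a) Suppose the cluster has at least $M$ sites. The first of its parts to reach $M$ sites has fewer than $2M$ sites, and hence diameter at most $6DM$. This contradicts sparseness. So the cluster has fewer than $M$ sites.

(b) By Lemma 1, the closure of a cluster lies within distance $D$ of its bounding box. These closures are therefore at mutual distance more than $D$. No site has neighbours in two of them, so their union is $\langle X\rangle_\Lambda$. For the last assertion, note that $\operatorname{diam}K\ge G(M)-4D\ge3DM$, and apply (a). ∎

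Put $M_0=6rd$. For fixed $M\ge M_0$,
$$\mathbb P\big(A\cap[5n]^d\text{ is not $M$-sparse}\big)=O(n^dp^M)\le p^{M/2}.\tag{3}$$

### Germs

Suppose $\Lambda$ has at least two free directions. A *germ* is either a single site of $\Lambda$, or a disjoint union of two germs (its *children*) whose closures are within distance $D$.

The closure of a germ is connected, because each newly infected site has an infected neighbour in $\Lambda$. For finite $X\subset\Lambda$, merging germs for as long as possible shows that every component of $\langle X\rangle_\Lambda$ is the closure of a germ contained in $X$.

By Lemma 1(a), a germ and its closure have the same range in each free direction. The length of this range is at most the sum of the children's lengths plus $D$. Similarly, the diameter of the closure is at most the sum of the diameters of the children's closures plus $3D$. Descending through children gives the Aizenman–Lebowitz property:

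**(AL)** Let "size" mean the diameter of the closure, or the length of the range in a free direction, or the sum of two such lengths. For $t\ge3D$, every germ of size at least $t$ contains a germ of size in $[t,3t]$.

## 3. The key estimate and growth of a row

For $I\subset[d]$ let $\Omega_I=\mathbb Z^I\times\mathbb N^{[d]\setminus I}$. Let $X=A\cap[5n]^d$, and let $\mathcal E_I$ be the event that $\langle X\rangle_{\Omega_I}$ has a component of diameter at least $n$.

**Proposition 3.** *Fix $\varepsilon>0$. If $|I|\ge3$, then $\mathbb P(\mathcal E_I)\le e^{-n}$. If $|I|=2$, then $\mathbb P(\mathcal E_I)\le e^{-(2-\varepsilon)F}$.*

Suppose first that a component has extent at least $n$ in a direction $i$ with $|I\setminus\{i\}|\ge2$. By (P3), $X$ traverses $\lfloor n/G(M_0)\rfloor$ consecutive slabs of thickness $G(M_0)$, each with at least two free directions. By Lemma 2(b), $X$ fails to be $M_0$-sparse in each of them. By (3) and independence, this has probability at most $O(n)p^{\lfloor n/G(M_0)\rfloor}\le e^{-n}$.

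This proves the case $|I|\ge3$. For $|I|=2$ it remains to show that, for every $\varepsilon>0$,
$$\mathbb P(X\text{ contains a germ of length more than $n$ in a free direction})\le e^{-(2-\varepsilon)F}.\tag{4}$$

**Notation for Sections 3–5.** Relabel the directions so that $I=\{1,2\}$ and $a=a_1\le a_2=b$. We assume nothing about the order of the other $a_i$. Define $\kappa$, $g$ and $F$ from this pair $(a,b)$ and $r$.

For small $p$, formula (2) is minimised by the two smallest ranges. Indeed, increasing $a$ increases its order. Increasing $b$ leaves $\kappa$ unchanged and increases either the order or the constant. It therefore suffices to prove (4) with the relabelled $F$.

Closures are now taken in $\Omega=\mathbb Z^2\times\mathbb N^{d-2}$ unless stated otherwise. Call the first two coordinates $x$ and $y$. The *width* and *height* of a set are the lengths of its ranges in these coordinates. *Rows* and *columns* are the lines in the $x$- and $y$-directions of the plane $\Pi=\mathbb Z^2\times\{1\}^{d-2}$. For $R\subset\mathbb Z^2$, put $X(R)=X\cap(R\times\mathbb N^{d-2})$.

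Row $y$ is the unique edge of $\Omega^y=\mathbb Z\times[y,\infty)\times\mathbb N^{d-2}$. A *helping set* for row $y$ is a subset of $\Omega^y$ with exactly $a$ sites that spreads in $\Omega^y$.

**Lemma 4.** *Up to translation along the row, a row has exactly $\kappa$ helping sets. If $a\ge2$, each of them meets the row. If the $x$-coordinates of a helping set lie in an interval $H$, then it infects the segment of the row over $H$, even when only sites of this segment are updated.*

*Proof.* Call the row $E$. A site of $E$ needs $a$ infected neighbours in $\Omega^y$, and has $r-a$ neighbours in $\Omega^y\setminus E$. All other sites need at least $a+1$ infected neighbours in $\Omega^y$. For $a=1$, the helping sets are therefore the sites of $E$ and their neighbours, and the claims follow.

Let $a\ge2$ and let $K$ be a helping set. The first newly infected site $z$ lies on $E$ and is a neighbour of every site of $K$. So $K\setminus E$ lies in the hyperplane through $z$ perpendicular to $E$.

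Suppose $|K\setminus E|\ge2$, and consider the union of this hyperplane with $K\cap E$. Any other site of $E$ has at most $a-1$ neighbours in the union, and any other site off $E$ has at most two. So the union is closed, contradicting that $K$ spreads. Hence $|K\setminus E|\le1$, and no site off $E$ is ever newly infected.

The helping sets inside $E$ are the translates of members of $\mathcal Z_a$. The others are exactly the sets $(Z\setminus\{z\})\cup\{z'\}$, where $(Z,z)$ is a translate of a pair counted by $v_a$ and $z'$ is one of the $r-a$ neighbours of $z$ off $E$. This gives $\kappa$ sets.

Finally, as in Lemma 1(b), $a$ consecutive sites of $E$ are infected before the infection leaves the $x$-range of $K$. They infect the whole segment. ∎

Fix $M$. An *up-witness* for row $y$ is a subset of $\Omega^y$ of diameter less than $3DM$ that spreads in $\Omega^y$. *Down-witnesses* are defined by reflecting the $y$-coordinate. By Lemma 1(a), every site of a witness is at distance less than $G(M)$ from its row. A witness has at least $a$ sites. If it has exactly $a$, it is a helping set or a reflected helping set.

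**Lemma 5.** *Suppose a finite $M$-sparse set $V$ traverses the slab $\{y\in J\}$ of $\Omega$. Let $j,j'\in J$ with $j'-j\ge G(M)$. Then $V$ contains an up-witness for row $j$ or a down-witness for row $j'$.*

*Proof.* By (P3), the part of $V$ in the slab $\{j\le y\le j'\}$ traverses that slab. By Lemma 2, one of its clusters $K$ spreads there, and $\operatorname{diam}K<3DM$. The edges of this slab are rows $j$ and $j'$. Say $K$ infects row $j$. By Lemma 1(a), its closure lies in $\{y<j+3DM+2D\}$. By (P2), $K$ spreads in $\Omega^j$. The other case is symmetric. ∎

A row is *helped over $H$* if $A$ contains a helping set for it with $x$-coordinates in $H$. Put $\hat p=-\log(1-p^a)\sim p^a$.

**Lemma 6.** *Let $H$ be an interval of length $w$.*

*(a) A given row is helped over $H$ with probability at most $1-e^{-\kappa\hat pw}$. For fixed $\eta>0$ and $w$ larger than a constant depending on $\eta$, this probability is at least $1-e^{-(1-\eta)\kappa p^aw}$.*

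*(b) If $a=b=1$, the probability $\pi_k$ that $k$ given consecutive rows are all helped over $H$ satisfies $e^{-(k+1)g(\hat pw)}\le\pi_k\le e^{-kg(\hat pw)}$.*

*Proof.* (a) There are at most $\kappa w$ candidate sets, so Harris's inequality gives the upper bound. For the lower bound, take $\lfloor w/k\rfloor$ disjoint subintervals of a large constant length $k$. By Bonferroni's inequality, the row is helped over each of them with probability at least $\kappa(k-2a)p^a-O(p^{a+1})$. These events are independent.

(b) The helping sites for row $y$ form $r$ segments. Of these, $r-1$ have second coordinate $y$, and the last lies in row $y+1$ and also helps that row. With $q=(1-p)^w$, conditioning on the first $r-1$ segments gives
$$\pi_k=(1-q^{r-1})\pi_{k-1}+q^{r-1}(1-q)\pi_{k-2},\qquad\pi_0=\pi_{-1}=1.$$
By (1) and induction, $\beta^{k+1}\le\pi_k\le\beta^k$. ∎

## 4. Proof of (4) when $a<b$

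Fix a large integer $N$. Put $\eta=(b-a)/N$ and $G=G(M_0)$. For $3\le i\le N-1$ define
$$t_i=a+i\eta,\qquad h_i=p^{-t_i},\qquad w_i=(i-2)\eta\,\ell p^{-a}/\kappa .$$
We show that a germ of height about $h_i$ forces about $w_i$ consecutive columns, each costing a factor of about $p^{b-t_i}$.

### Step 1: good bands

Partition the $y$-axis into intervals of length $3\lceil p^{-(i-1)\eta}\rceil$, called *$i$-bands*. An $i$-band $J$ with middle third $J'$ is *good* if both of the following hold:

* $X(\mathbb Z\times J)$ is $M_0$-sparse;
* there is no interval $H$ with $|H|\le w_i$ such that $X(H\times J')$ traverses $\{y\in J'\}$.

We claim that a band is good with probability $1-o(1)$. Fix $H$ with $|H|\le w_i$, and use witnesses with $M=M_0$. Over $H$, a row has at most $\kappa w_i$ possible up-witnesses of size $a$, and $O(w_i)$ larger ones. By Harris's inequality, none is present with probability at least
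$$(1-p^a)^{\kappa w_i}(1-p^{a+1})^{O(w_i)}\ge\tfrac12p^{(i-2)\eta}.$$
These events are independent for rows at least $G$ apart. So, except with probability $\exp(-\Omega(p^{-\eta}))$, some row in the lowest third of $J'$ has no up-witness over $H$, and some row in its highest third has no down-witness over $H$. The claim follows from Lemma 5, (3), and a union bound over $H\subset[5n]$.

An interval of length at least $h_i$ contains at least $p^{-a-\eta}/4$ of the $i$-bands, and these are good independently. Hence the following holds except with probability $\exp(-p^{-a-\eta})$:
$$\text{for each $i$, every interval $Y\subset[5n]$ with $|Y|\ge h_i$ contains a good $i$-band.}\tag{5}$$

### Step 2: passable blocks

Fix an integer $k>G/\eta$ and let $M_1=\max(M_0,2bk)$. Partition the $x$-axis into *blocks* of length $k$. For an interval $Y$, call a block $H$ *$Y$-passable* if at least one of the following holds:

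* $X(H\times Y)$ is not $M_1$-sparse;
* for every interval $H'\subset H$ with $|H'|\ge G$, some cluster of $X(H\times Y)$ spreads in the slab $\{x\in H'\}$.

We claim that if $|Y|\le3h_i$, then
$$\mathbb P(H\text{ is $Y$-passable})\le p^{(1-\eta)(b-t_i)k}.\tag{6}$$

By (3), the first alternative has probability at most $p^{bk}$. Suppose that it fails and the second holds. Start with $H'=H$. While $|H'|>G$, choose a cluster that spreads in $\{x\in H'\}$. It infects one of the two end columns. *Assign* that column to the cluster and delete its coordinate from $H'$. In all, $k-G$ columns are assigned.

Suppose column $x_0$ is assigned to $K$. In the corresponding process, consider the first newly infected site of the hyperplane $\{x=x_0\}$. It has $2a$ neighbours off this hyperplane, and at most $r-a-b$ neighbours in the hyperplane but outside $\Omega$. So $K$ has at least $b-a$ sites in the hyperplane.

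When $K$ receives its last column, it has at least $b$ sites in the current slab, since it spreads there. That slab excludes the hyperplanes of its earlier columns. So a cluster that receives $j\ge1$ columns satisfies
$$|K|\ge b+(j-1)(b-a).$$

By Lemmas 2(a) and 1(a), such a cluster has bounded diameter and lies at bounded distance from $\Pi$. There are therefore $O(h_i)$ possibilities for it. The sum of $p^{|K|}$ over these is
$$O\big(p^{\,b-t_i+(j-1)(b-a)}\big)=O\big(p^{(b-t_i)j}\big),$$
because $t_i\ge a$. Distinct clusters are disjoint, and there are $O(1)$ ways to split $k-G$ among them. A union bound gives probability $O(p^{(b-t_i)(k-G)})$. This proves (6), since $G<\eta k$ and $t_i<b$.

### Step 3: tall germs force runs of passable blocks

Assume (5). Let $K\subset X$ be a germ whose $y$-range $Y$ satisfies $h_i\le|Y|\le3h_i$. We claim that there are $m_i=\lfloor w_i/k\rfloor-1$ consecutive $Y$-passable blocks.

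Take a good $i$-band $J\subset Y$ with middle third $J'$. Let $S$ be a component of $\langle K\rangle_\Omega\cap\{y\in J'\}$ that crosses $J'$. By (P1), $K\cap S$ traverses $\{y\in J'\}$. Since $J$ is good, $S$ has width more than $w_i$. So its $x$-range contains $m_i$ consecutive blocks.

Suppose one of these blocks, $H$, is not $Y$-passable. Then $X(H\times Y)$ is $M_1$-sparse, and there is an interval $H'\subset H$ with $|H'|\ge G$ such that none of its clusters spreads in $\Lambda'=\{x\in H'\}$. Take a connected set $S'\subset S\cap\Lambda'$ that crosses $H'$. By (P1), $S'\subset\langle X(H\times Y)\rangle_{\Lambda'}$.

By Lemma 2(b), $S'$ lies in the closure of one cluster, and this cluster is not $M_0$-sparse. The cluster has diameter less than $3DM_1$, so by Lemma 1 it lies at bounded distance from $S'$. Since $S'\subset\{y\in J'\}$, the cluster is contained in $X(\mathbb Z\times J)$. This contradicts the goodness of $J$ and proves the claim.

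### Step 4: adding up the cost

Suppose (5) holds and $X$ contains a germ of height at least $h_{N-1}$. By (AL) and Step 3, for each $i$ there are an interval $Y_i$ with $|Y_i|\le3h_i$ and a run of $m_i$ blocks that are $Y_i$-passable. There are $n^{O(1)}$ choices for all these intervals and runs.

Fix one choice and put $m_2=0$. For $i=3,\dots,N-1$ in turn, select from the $i$-th run $m_i-m_{i-1}$ blocks not selected before. Events in distinct blocks are independent, and $k(m_i-m_{i-1})=\eta\ell p^{-a}/\kappa+O(1)$. By (6), the total probability is at most
$$n^{O(1)}\exp\Big(-(1-\eta)\frac{\ell^2p^{-a}}{\kappa}\sum_{i=3}^{N-1}\eta\,(b-t_i)\Big).$$
The sum equals $(b-a)^2(N-2)(N-3)/(2N^2)$. For large $N$ the bound is therefore at most $e^{-(2-\varepsilon/2)F}$.

It remains to consider a germ of width more than $n$ whose $y$-range $Y$ has $|Y|<h_{N-1}$. By (P3) and Lemma 2(b), for each block $H$ in its $x$-range, either $H$ is $Y$-passable or $X(H\times Y)$ is not $M_0$-sparse. For fixed $Y$, these events are independent over $H$, and have probability $o(1)$ by (3) and (6). There are at least $n/k-2$ such blocks, so this case has probability at most $e^{-n}$.

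Since $F=o(p^{-a-\eta})$ and $F=o(n)$, this proves (4). ∎

## 5. Proof of (4) when $a=b$

**Lemma 7.** *The function $g$ is positive, smooth, decreasing, convex and integrable.*

*Proof.* This is clear for $a\ge2$. For $a=1$, put $k=r-1$, $s=q^k$ and $\gamma=1-\beta$. By (1), $\beta>1-s$, which gives integrability. Equation (1) also reads $\beta\gamma=s(q-\gamma)$. Let
$$S=\beta-\gamma+s>0,\qquad\mu=\frac{q+k(q-\gamma)}{S}>0.$$
Differentiating twice in $x$ gives $\gamma'=-s\mu$ and
$$\gamma''S/s=\mu\,(2s\mu-2ks+kS)+(k+1)q .$$
Moreover,
$$S\,(2s\mu-2ks+kS)=2sq+k(\beta^2+\gamma^2-s^2).$$
Since $\beta\ge1-s\ge k(1-q)q^{k-1}$, we have $0\le s-\gamma=s(1-q)/\beta\le q/k$. Hence $k(s^2-\gamma^2)\le2sq$, and so $\gamma''>0$. Thus $\gamma$ is decreasing and convex, and so is $g=-\log(1-\gamma)$. ∎

Fix a small $\eta>0$ and let $\psi(x)=g(\eta+\hat px)$. We consider rectangles $R\subset[5n]^2$, of width $w$ and height $h$, with
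$$\phi(R):=w+h\le3p^{-a}/\eta .$$
On this range, $\psi$ lies between the positive constants $\psi_-=g(\eta+4/\eta)$ and $\psi_+=g(\eta)$. There are at most $p^{-9r}$ such rectangles. Put
$$c=30r,\qquad T=\lceil2c\ell/(\eta\psi_-)\rceil,\qquad\text{so that}\quad e^{-\eta\psi_-T}\le p^{2c}.$$

### The cost function

Following [H], define
$$W(R)=\inf\int\psi(y)\,dx+\psi(x)\,dy,$$
where the infimum is over piecewise linear, coordinatewise nondecreasing paths from $(0,0)$ to $(w,h)$. For $R'\subset R$ with dimensions $w',h'$, put
$$U(R',R)=\psi(h')(w-w')+\psi(w')(h-h').$$
We need three properties.

**(W1)** $W(R)\le W(R')+U(R',R)$. This holds because $\psi$ is decreasing.

**(W2)** If $R$ is the bounding rectangle of two rectangles $R_1,R_2$ within distance $D$, then $W(R)\le W(R_1)+W(R_2)+2D\psi_+$.

To see this, first follow a path to the dimensions $(w_1,h_1)$ of $R_1$. Given a path $(x(t),y(t))$ for $R_2$, continue along $(\min(w_1+x(t),w),\min(h_1+y(t),h))$. This continuation has coordinates at least $x(t),y(t)$ and moves no faster, so it costs no more than the path for $R_2$. A length of at most $2D$ remains.

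**(W3)** $W(R)\ge2\int_0^{\phi(R)/2}\psi$.

To see this, let $V$ be the symmetric function with $V(x,y)=2\int_0^x\psi+(y-x)\psi(x)$ for $x\le y$. It is continuously differentiable. For $x\le y$ we have $\partial_yV=\psi(x)$, and by convexity $\partial_xV=\psi(x)+(y-x)\psi'(x)\le\psi(y)$. So $W(R)\ge V(w,h)$. This is at least $2\int_0^{(w+h)/2}\psi$ because $\psi$ is decreasing.

### One step of growth

Let $\mathcal I(R)$ be the event that $X$ contains a germ whose projection to $\mathbb Z^2$ has bounding rectangle $R$. It is increasing and depends only on $X(R)$.

For $R'\subset R$, the four *strips* are the parts of $R$ above, below, left of and right of $R'$. They overlap in the four *corners*. The *core* of a strip is the strip without the corners.

Let $\mathcal D(R',R)$ be the event that, for each strip $B$ of thickness at least $D$, the set $X(B)$ traverses the corresponding slab. For example, the slab of the top strip is $\{y\in J\}$, where $J$ is the $y$-range of that strip. This event depends only on $X(R\setminus R')$. By (P3), $\mathcal I(R)\subset\mathcal D(R',R)$.

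**Lemma 8.** *If $\phi(R)-\phi(R')\le4T$, then $\mathbb P(\mathcal D(R',R))\le p^{-1}e^{-U(R',R)}$.*

*Proof.* Write $U=U(R',R)$. Since $U\le4T\psi_+=O(\ell)$, we can fix a constant $M\ge M_0$ with $p^{M/2}\le e^{-U}$ for all such pairs of rectangles. Put $G=G(M)$.

Let $Z$ be the set of sites of $X(R\setminus R')$ within distance $G$ of $\Pi$. Call a site of $Z$ *exceptional* if it lies over a corner, or if at least $a$ other sites of $Z$ are within distance $G$ of it. The expected number of exceptional sites is
$$O(T^2p+Tp^{-a}p^{a+1})\le p^{1/2}.$$
Sites at mutual distance more than $2G$ are exceptional independently. So the probability that there are $M$ exceptional sites at mutual distance more than $2G$ is at most $p^{M/2}$. Together with (3), this shows that outside an event of probability $2e^{-U}$, the set $X$ is $M$-sparse and there are $O(1)$ exceptional sites. Assume this, and assume $\mathcal D(R',R)$.

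Consider the top strip $B$, with $k$ rows. Let $j$ be its lowest row with no up-witness in $X(B)$, if there is one. By Lemma 5, all its rows from $j+G$ upwards have down-witnesses in $X(B)$. Discard the rows in $[j,j+G)$, and the rows whose $y$-coordinate is within $G$ of that of an exceptional site. Only $O(1)$ rows are discarded.

The witnesses of the remaining rows contain no exceptional site. So they lie over the core and have exactly $a$ sites. They are therefore helping sets, reflected in the case of rows above $j$.

There are $T^{O(1)}$ choices for $j$ and the discarded rows. Fix one, and consider the event that every remaining row has such a helping set over the core. We claim that it has probability at most
$$e^{-(k-O(1))g(\hat pw')}\le O(1)\,e^{-k\psi(w')}.$$
Here $k-O(1)\geq 0$ is the number of remaining rows.

* If $a\ge2$, a helping set meets its row and lies on one side of it. Also, rows of opposite orientations are more than $G$ apart. So different rows have different helping sets. The sets found above are in fact disjoint, since a common site would be exceptional. We include disjointness in the event, and apply the BK inequality and Lemma 6(a).
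* If $a=1$, apply Lemma 6(b) to each maximal run of remaining rows. A run uses only its own $y$-coordinates and the next one in its direction of growth. So different runs are independent.

The same argument applies to the other three strips. The four cores are disjoint, so
$$\mathbb P(\mathcal D(R',R))\le(2+T^{O(1)})e^{-U}\le p^{-1}e^{-U}.\qquad∎$$

### Induction over rectangles

**Lemma 9.** *If $T<\phi(R)\le3p^{-a}/\eta$, then $\mathbb P(\mathcal I(R))\le p^ce^{-(1-\eta)W(R)}$.*

*Proof.* We use induction on $\phi(R)$. If $\phi(R)\le4T$, apply Lemma 8 with $R'$ a single site. Then $U\ge(T-1)\psi_-$ and $W(R)\le U+2\psi_+$. So $\mathbb P(\mathcal I(R))=O(p^{2c-1})e^{-(1-\eta)W(R)}$, which suffices.

Now let $\phi(R)>4T$, and take a germ realising $\mathcal I(R)$. Pass to the child with larger $\phi$ for as long as that child has $\phi>\phi(R)-T$. We reach a germ with rectangle $R'$, whose children have rectangles $R_1,R_2$, such that
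$$\phi(R')>\phi(R)-T\ge\phi(R_1)\ge\phi(R_2).$$

*Case 1: $\phi(R_2)\le T$.* Then $T\le\phi(R)-\phi(R_1)\le2T+2D\le3T$, so $\phi(R_1)>T$. The independent events $\mathcal I(R_1)$ and $\mathcal D(R_1,R)$ both occur, and $e^{-\eta U(R_1,R)}\le p^{2c}$. By induction, Lemma 8 and (W1), this has probability at most $p^{3c-1}e^{-(1-\eta)W(R)}$.

*Case 2: $\phi(R_2)>T$.* Then $\mathcal I(R_1)$ and $\mathcal I(R_2)$ occur disjointly, and the independent event $\mathcal D(R',R)$ occurs. By the BK inequality, induction, Lemma 8, (W1) and (W2), this has probability $O(p^{2c-1})e^{-(1-\eta)W(R)}$.

There are at most $p^{-27r}$ choices for $(R',R_1,R_2)$. Since $2c-1-27r>c$ and the implicit constants do not depend on $R$, the induction closes. ∎

By (AL), a germ as in (4) contains a germ whose rectangle satisfies $p^{-a}/\eta\le\phi\le3p^{-a}/\eta$. By Lemma 9, (W3) and a union bound, this has probability at most
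$$\exp\Big(-\frac{2(1-\eta)}{\hat p}\int_\eta^{1/(2\eta)}g\Big).$$
Taking $\eta$ small proves (4). This completes the proof of Proposition 3. ∎

## 6. Small cubes are not filled

We return to the original labelling of the directions. Fix $\varepsilon\in(0,1)$ and define
$$n_2=n,\qquad n_3=\lceil e^{(1-\varepsilon)F}\rceil,\qquad n_{m+2}=\lceil\exp(n_{m+1}/n_m)\rceil .$$
By induction, $n_m=n_{m+1}^{o(1)}$. Hence $\log_{(d-1)}n_{d+1}=(1-\varepsilon+o(1))F$.

**Proposition 10.** *Let $2\le m\le d$. Let $\Lambda$ be a domain with at least $m$ free directions and with $|\Lambda_i|\ge10n$ for all $i$. Let $Q$ be a cube of side at most $4n_{m+1}$. Then $\langle A\cap Q\rangle_\Lambda$ has a component of diameter at least $n_m$ with probability at most $p$.*

*Proof.* If there is such a component, then by (AL) there is a germ $K\subset A\cap Q$ whose closure $S$ has diameter in $[n_m,3n_m]$. Let $v$ be the coordinatewise minimum of $S$, and let $C=v+[0,3n_m]^d\supset S$. There are $O(n_{m+1}^d)$ choices for $v$. We use induction on $m$.

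*The case $m=2$.* Call an endpoint of $\Lambda_i$ *near* if it is within distance $D$ of $[v_i,v_i+3n]$. Each direction has at most one near endpoint. Enlarge $\Lambda$ by moving all other endpoints to infinity. By (P2), $S$ is still infected by $K$.

After a translation and reflections, the enlarged domain is some $\Omega_I$ with $|I|\ge2$, and $C\cap\Lambda\subset[5n]^d$. So a given $v$ contributes at most $\mathbb P(\mathcal E_I)$.

We have $|I|=2$ only if $\Lambda$ has exactly two free directions and every other direction has a near endpoint. This leaves $O(n_3^2n^{d-2})$ choices for $v$. By Proposition 3, the total probability is at most
$$O(n_3^2n^{d-2})\,e^{-(2-\varepsilon)F}+O(n_3^d)\,e^{-n}\le p .$$

*The case $m\ge3$.* In some direction, the range of $S$ contains at least $n_m/(20n_{m-1})$ consecutive intervals of length $10n_{m-1}$, starting at the corresponding coordinate of $v$. Each interval defines a slab $\Lambda'$ with at least $m-1$ free directions. By (P3), $\langle A\cap C\rangle_{\Lambda'}$ has a component of diameter at least $n_{m-1}$.

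For fixed $v$ and a fixed direction, these events are independent. By induction, each has probability at most $p$. The total is at most
$$O(n_{m+1}^d)\,p^{\,n_m/(20n_{m-1})}=O(1)\,\big(e^dp^{1/20}\big)^{n_m/n_{m-1}}\le p.\qquad∎$$

If $n<L\le n_{d+1}$, choose $m$ with $n_m<L\le n_{m+1}$. Proposition 10 with $\Lambda=\mathbb Z^d$ gives $P(L,p)\le p$. If $G(M_0)\le L\le n$, then $P(L,p)\le p$ by Lemma 2(b) and (3). If $L<G(M_0)$, then $P(L,p)\le pL^d=O(p)$. As $\varepsilon$ is arbitrary, this proves the first half of the Theorem.

## 7. Large cubes are filled

Let $\emptyset\ne I\subset[d]$. Identify a box $B\subset\mathbb Z^I$ with $B\times\{1\}^{[d]\setminus I}$. Start from $A\cap B$, update only sites of $B$, and use the threshold $\sum_{i\in I}a_i$.

* $B$ is *filled* if it becomes fully infected when only neighbours in $B$ are counted.
* $B$ is *filled with help* if it becomes fully infected when neighbours in $A\cap(B\times\mathbb N^{[d]\setminus I})$ are counted too.

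We use the same terms for translates. Let $q_m(N)$ be the minimum, over $|I|=m$, of the probability that $[N]^I$ is filled. Let $q_m^*(N)$ be the probability that $[N]^{\{1,\dots,m\}}$ is filled with help. Then $q_d^*(L)=P(L,p)$.

Suppose a box in $\mathbb Z^I$ with all sides at least $D$ is infected. Each site of an adjacent layer perpendicular to $e_i$ has $a_i$ neighbours in that box. So the layer becomes infected if it is filled as a box in $\mathbb Z^{I\setminus\{i\}}$. In the process with help, it suffices that a layer on the positive side is filled with help, provided the next $D$ layers lie in the ambient box.

Put $\sigma=d2^d$. For $m\ge2$ and $Q\ge D$ we obtain two estimates. Both also hold with help, with $q_m^*$ in place of $q_m$ and with $q_{m-1}$ unchanged.

**(G1)** If an increasing event $E$ ensures that $[Q]^m$ becomes infected in the process on $[N]^m$, then $[N]^m$ is filled with probability at least
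$$\mathbb P(E)\prod_{j=Q}^{N-1}q_{m-1}(j)^\sigma .$$

Indeed, passing from side $j$ to side $j+1$ takes $m$ layers, each a union of at most $2^d$ cubes of side $j$. Now apply Harris's inequality.

**(G2)** If an $m$-dimensional box $B$ has all sides at least $Q$ and contains $\nu$ disjoint cubes of side $Q$, then
$$\mathbb P(B\text{ is not filled})\le e^{-\nu q_m(Q)}+d\,|B|\,(1-q_{m-1}(Q)).$$

Indeed, suppose one of the $\nu$ cubes is filled, and so is every $(m-1)$-dimensional cube of side $Q$ in $B$. Then an infected cube of side $Q$ infects each of its unit translates in $B$, and hence all of $B$.

### A crude bound

Put $Q_1=n$, $Q_m=\lceil\exp(Q_{m-1}^{d+1})\rceil$ and $\theta=3^{-d}$.

**Lemma 11.** *For $N\ge Q_m$ we have $1-q_m(N)\le\exp(-N^\theta)$. For $m\ge2$ and all $N$ we have $q_m(N)\ge Q_m^{-1/4}$.*

*Proof.* We prove the first bound with the larger exponent $\theta_m=\frac12\,3^{1-m}$, by induction on $m$. For $m=1$, any $a_d$ consecutive infected sites fill an interval. So $1-q_1(N)\le\exp(-p^{a_d}\lfloor N/a_d\rfloor)\le\exp(-\sqrt N)$.

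Let $m\ge2$. Apply (G1) to the event $[Q_{m-1}]^m\subset A$. It gives $q_m(N)\ge\frac12p^{Q_{m-1}^m}\ge Q_m^{-1/4}$ for $N\ge Q_{m-1}$, and this bound is trivial for smaller $N$. For $N\ge Q_m$, apply (G2) with $Q=\lfloor\sqrt N\rfloor$ and $\nu\ge\sqrt N$ to get
$$1-q_m(N)\le\exp(-N^{1/4})+dN^m\exp(-Q^{\theta_{m-1}})\le\exp(-N^{\theta_m}).\qquad∎$$

### Growth in the plane

**Lemma 12.** *Fix $\varepsilon>0$. For all $N\ge2n$ we have $q_2^*(N)\ge e^{-(2+\varepsilon)F}$.*

*Proof.* By (G1) and Lemma 11, it suffices to infect $[n]^2$ with probability at least $e^{-(2+\varepsilon/2)F}$. By Lemma 4, an infected rectangle $[w]\times[h]$ with $h\ge D$ gains the next row if that row is helped over $[w]$. All events below are increasing, so by Harris's inequality we may multiply their probabilities. Fix a small $\eta>0$.

*The case $a=b$.* Let $t=\lceil p^{-1/3}\rceil$. The event $[t]^2\subset A$ has probability $e^{-o(F)}$. By Lemma 6, applied to rows and to columns, $[jt]^2$ grows to $[(j+1)t]^2$ on an increasing event of probability at least
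$$\exp\big(-2(t+1)\,g((1-\eta)p^ajt)\big).$$
Since $g$ is decreasing, the product over $j\ge1$ is at least $\exp\big(-\frac{2(t+1)}{(1-\eta)t}F\big)$. Stop when the side reaches $n$.

*The case $a<b$.* Put
$$\kappa'=(1-\eta)\kappa,\qquad w_0=\lceil p^{-a}\rceil,\qquad h(w)=\min\{n,\lceil p^{-a}e^{\kappa'p^aw}\rceil\}.$$
Require that $A$ contains $[D]\times[h(w_0)]$ and $[w_0]\times[D]$. This has probability $e^{-O(p^{-a}\ell)}$, and it infects $[w_0]\times[h(w_0)]$.

Given the infected rectangle $[w]\times[h(w)]$, first add a column. It suffices that the column contains $b$ consecutive sites of $A$, which has probability $\Omega(\min\{1,p^bh(w)\})$. Then add $h(w+1)-h(w)=O(e^{\kappa'p^aw})$ rows. By Lemma 6(a), each is helped with probability at least $1-e^{-\kappa'p^aw}$. So all of them are helped with probability $\Omega(1)$.

After $O(p^{-a}\ell)$ steps the height is $n$. With probability $1-o(1)$, every remaining column of $[n]^2$ contains $b$ consecutive sites of $A$. The negative logarithm of the total probability is at most
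$$\sum_{w\ge1}\big((b-a)\ell-\kappa'p^aw\big)_++O(p^{-a}\ell)\le\frac{(b-a)^2\ell^2}{2\kappa'p^a}+o(F)=\frac{2+o(1)}{1-\eta}F .$$

In both cases, taking $\eta$ small finishes the proof. ∎

### Induction on the dimension

Fix $\varepsilon\in(0,1/2)$, and put
$$N_2=\lceil e^{(1+3\varepsilon)F}\rceil,\qquad N_{m+1}=\lceil\exp(N_m^{1+\varepsilon})\rceil .$$
By induction, $Q_{m-1}=N_m^{o(1)}$, and hence $\log Q_m=N_m^{o(1)}$.

**Proposition 13.** *For each $2\le m\le d$ there is $\delta>0$ such that $1-q_m^*(N)\le\exp(-N^\delta)$ for all $N\ge N_m$.*

*Proof.* For $m=2$, use (G2) with $Q=\lfloor N^{\varepsilon/2}\rfloor\ge2n$ and $\nu\ge N^{2-\varepsilon}/4$. By Lemma 12,
$$q_2^*(Q)\ge N^{-(2+\varepsilon)/(1+3\varepsilon)}\ge N^{-2+2\varepsilon}.$$
By Lemma 11, the failure probability is at most $\exp(-N^\varepsilon/4)+dN^2\exp(-Q^\theta)$, as required.

Suppose the claim holds for some $m<d$. Put $h=Q_mN_m^2$, so that $\log h=N_m^{o(1)}$. For $N\ge2h$, we fill $[N]^{m+1}$ with help in four stages.

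1. Fill $[N_m]^{m+1}$. By (G1) with $Q=D$ and Lemma 11, this has probability at least $p^{D^d}Q_m^{-\sigma N_m}=\exp(-N_m^{1+o(1)})$.

2. Extend the box to length $h$ in direction $m+1$, using layers filled with help. By induction, some layer fails with probability at most $h\exp(-N_m^\delta)=o(1)$.

3. Extend the other sides to length $h$, one layer at a time. Each layer is an $m$-dimensional box with all sides in $[N_m,h]$ and one side equal to $h$. Apply (G2) with $Q=N_m$ and $\nu=Q_mN_m$. By Lemma 11, a given layer fails to be filled with probability at most $e^{-N_m}+dh^m\exp(-N_m^\theta)$. There are at most $dh$ layers, so all are filled with probability $1-o(1)$.

4. Grow from $[h]^{m+1}$ to $[N]^{m+1}$ by (G1). Since $h\ge Q_m$, the product in (G1) is at least $1/2$.

By Harris's inequality, $q_{m+1}^*(N)\ge\exp(-N_m^{1+o(1)})$, uniformly in $N\ge2h$.

Now let $N\ge N_{m+1}$ and $Q=\lfloor\sqrt N\rfloor$. Then $Q\ge2h$, so $q^*_{m+1}(Q)\ge N^{-1/4}$. By (G2) with $\nu\ge\sqrt N$ and Lemma 11,
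$$1-q_{m+1}^*(N)\le\exp(-N^{1/4})+dN^{m+1}\exp(-Q^\theta).$$
This proves the claim for $m+1$. ∎

Taking $m=d$ gives $P(L,p)\to1$ uniformly in $L\ge N_d$. Moreover,
$$\log_{(d-1)}N_d\le(1+\varepsilon)(1+3\varepsilon)(1+o(1))F .$$
As $\varepsilon$ is arbitrary, this proves the second half of the Theorem. ∎
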